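# Correlation Decay in O(N) Spin Systems up to the Tree Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The decay of correlations in the ferromagnetic $O(N)$ model is studied for arbitrary graphs, arbitrary nonnegative couplings and every spin dimension $N$. The two-point function is shown to be at most a sum over self-avoiding paths, in which an edge of strength $J$ contributes the Bessel ratio $\rho_N(J)=I_{N/2}(J)/I_{N/2-1}(J)$. This extends Fisher's 1967 bound for the Ising model to the Heisenberg model and to all higher $N$, and it holds with equality on trees. As a consequence, correlations decay exponentially on every graph of maximum degree $\Delta$ when $(\Delta-1)\rho_N(J)<1$, and this threshold cannot be improved. In the same range an aligned boundary does not break the symmetry. On $\mathbb Z^d$ the first correction in $1/d$ to the mean-field critical coupling is determined, uniformly in $N$. For the Heisenberg model on $\mathbb Z^3$ the mean-field lower bound $0.5$ on the critical coupling is raised to $0.65$.

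## I. Introduction

Many physical systems consist of unit vectors that tend to align with their neighbors. The standard description is the $O(N)$ model, in which every vertex of a graph carries a spin on the unit sphere of $\mathbb R^N$. The cases $N=1,2,3$ are the Ising, XY and classical Heisenberg models. A basic question is how strong the coupling $J$ can be before order spreads over long distances.

On a tree the question is easy. The relative rotations on different edges are independent, so every edge multiplies the correlation by the same factor $\rho_N(J)$. On the $\Delta$-regular tree the susceptibility is therefore finite exactly when $(\Delta-1)\rho_N(J)<1$. In [1] it is shown that, above this *tree threshold*, even a weakly coupled aligned boundary breaks the symmetry. On a graph with cycles, different paths share spins and the rotations are no longer independent.

For $N\le2$ the effect of cycles is well understood. In [2] the Ising two-point function is bounded by a sum over self-avoiding paths with weight $\tanh J$ per edge. For the XY model, the Fourier expansion has nonnegative terms, and the correlation inequalities of [3]–[5] are available. Recently, sampling algorithms that reach the tree threshold on general graphs were given in [6] for both models.

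These tools do not extend directly to $N\geq3$. In particular, the general inequality of [3] fails there [7]. The authors of [8]–[10] prove exponential decay for every $N$ under the mean-field condition $J\Delta<N$, and a log-Sobolev inequality is obtained in [11] under a spectral condition of the same type. Stronger results exist in special settings. Large $N$ on $\mathbb Z^d$ is treated in [12], and decay at all temperatures is reported in [13] for the Heisenberg model on $\mathbb Z^2$. In the opposite direction, long-range order on $\mathbb Z^d$, $d\ge3$, is established in [14].

To our knowledge, it has remained open for $N\ge3$ whether decay holds on all graphs up to the tree threshold. The gap is substantial. For the Heisenberg model with $\Delta=3$, the mean-field condition is $J<1$, whereas the tree threshold is $J\approx1.797$.

A related calculation appears in the treatment of phase noise by Pitarokoilis, Björnson and Larsson [15]. They integrate each unknown phase out exactly by a series expansion, which leaves Bessel factors, and they compare a receiver whose branches share one phase with a receiver whose branches have independent phases. Our argument for the paths of a spin system has a similar form. The spins along a path are integrated out one at a time, and the result is compared with a path whose rotations are independent.

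The series is organized with the loop representation of [10], [16], [17]. Extracting a self-avoiding path from it is related to the backbone of [18] and to loop erasure in [19], and the counting step is the Chinese restaurant construction [20]. The new step is an exact formula for the cost of adding one vertex to the path, together with a lower bound on this cost that is attained on trees.

We obtain the self-avoiding path bound for every $N$, which answers the question above affirmatively. No novelty is claimed for $N\le2$. The results cover free, periodic and aligned boundary conditions. Uniqueness of the Gibbs measure under arbitrary boundary conditions is not proved.

## II. System Model

Let $V$ be a finite set and let $J_{uv}=J_{vu}\ge0$, with $J_{vv}=0$. The pairs $\{u,v\}$ with $J_{uv}>0$ are the edges. Fix an integer $N\ge1$, and let $\mathrm d\sigma$ be the uniform probability measure on the unit sphere of $\mathbb R^N$. The spins have the joint density

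$$
p(\boldsymbol\sigma)=\frac1Z\exp\Big(\sum_{\{u,v\}}J_{uv}\,\sigma_u\cdot\sigma_v\Big),\tag{1}
$$

and $\langle\cdot\rangle$ denotes expectation under (1).

### A. A Single Edge

Write $[N]_n=N(N+2)\cdots(N+2n-2)$, with $[N]_0=1$. Integrating out one spin in a field $z\in\mathbb R^N$ gives

$$
F_N(|z|)=\int e^{z\cdot\sigma}\,\mathrm d\sigma=\sum_{n\ge0}\frac{|z|^{2n}}{2^n\,n!\,[N]_n}.\tag{2}
$$

For $N=2$ this is the function $I_0$ that appears in [15, Proposition 3]. The correlation across an isolated edge is

$$
\rho_N(J)=\frac{F_N'(J)}{F_N(J)}=\frac{I_{N/2}(J)}{I_{N/2-1}(J)}.\tag{3}
$$

In particular, $\rho_1(J)=\tanh J$ and $\rho_3(J)=\coth J-1/J$.

Comparing coefficients in (2) gives $F_N'=\frac JNF_{N+2}$ and $F_N=F_{N+2}+\frac JNF_{N+2}'$. Hence

$$
\rho_N(J)=\frac{J}{N+J\rho_{N+2}(J)}.\tag{4}
$$

The function $\rho_N$ increases from $0$ to $1$, because its derivative is a variance. By (4), $\rho_N(J)/J$ is decreasing, so

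$$
\rho_N(a+b)\le\rho_N(a)+\rho_N(b),\qquad a,b\ge0.\tag{5}
$$

### B. Loop Configurations

A *configuration* $\omega$ places $m_e\ge0$ labeled links on each edge $e$. Every link has one end at each endpoint of its edge. The number of ends at each vertex $v$ is required to be even, say $2n_v$, and $\omega$ also specifies a pairing of these ends. The links and the pairings form closed *loops*.

Let $A\subseteq V$. For a vertex $v$, put $N_v=N+2$ if $v\in A$ and $N_v=N$ otherwise. For a loop $\ell$, put $N_\ell=N+2$ if $\ell$ visits $A$ and $N_\ell=N$ otherwise. Define

$$
w_A(\omega)=\prod_e\frac{J_e^{m_e}}{m_e!}\ \prod_v\frac1{[N_v]_{n_v}}\ \prod_\ell N_\ell,
\qquad Z_A=\sum_\omega w_A(\omega).\tag{6}
$$

It is shown in Appendix A that $Z_\emptyset=Z$ and that $1\le Z_A\le Z$. Expectation under the probability weights $w_A/Z_A$ is denoted by $\mathbb E_A$.

Removing the pairing at a vertex $v$ cuts the loops through $v$ into $n_v$ *arcs*. Each arc starts and ends at $v$ and does not visit $v$ in between. For $v\notin A$, let $j_{v,A}(\omega)$ be the number of these arcs that visit $A$.

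## III. Correlation Bounds

In this section the two-point function is first expanded exactly and then bounded. A *path* $\eta:x\to y$ is a sequence of distinct vertices $x=\eta_0,\ldots,\eta_n=y$ in which consecutive vertices are joined by an edge. Its length is $|\eta|=n$. For $x=y$ the only path has length zero.

**Proposition 1.** For all $x,y\in V$,

$$
\langle\sigma_x\cdot\sigma_y\rangle=\sum_{\eta:x\to y}\frac{Z_{\{\eta_0,\ldots,\eta_{|\eta|}\}}}{Z}\prod_{i=1}^{|\eta|}\frac{J_{\eta_{i-1}\eta_i}}{N}.\tag{7}
$$

*Proof:* See Appendix A-D. ∎

The ratio in (7) contains all the interaction between a path and the rest of the system. The next result describes how it changes when one vertex is added.

**Proposition 2.** For $A\subseteq V$ and $v\notin A$,

$$
N\frac{Z_A}{Z_{A\cup\{v\}}}=N+2\,\mathbb E_{A\cup\{v\}}[j_{v,A}]\ \ge\ N+\sum_{u\in A}J_{uv}\,\rho_{N+2}(J_{uv}).\tag{8}
$$

*Proof:* See Appendix A-C. ∎

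Together, the two propositions give the main result.

**Proposition 3.** For every $N\ge1$, every finite system (1) and all $x,y\in V$,

$$
0\le\langle\sigma_x\cdot\sigma_y\rangle\le\sum_{\eta:x\to y}\ \prod_{i=1}^{|\eta|}\frac{J_{\eta_{i-1}\eta_i}}{N+\sum_{l<i}J_{\eta_l\eta_i}\,\rho_{N+2}(J_{\eta_l\eta_i})}.\tag{9}
$$

In particular,

$$
\boxed{\ \langle\sigma_x\cdot\sigma_y\rangle\le\sum_{\eta:x\to y}\ \prod_{e\in\eta}\rho_N(J_e).\ }\tag{10}
$$

If the graph is a tree, (10) is an equality.

*Proof:* All terms of (7) are nonnegative. For a given path, put $A_i=\{\eta_0,\ldots,\eta_i\}$. The identity in (8), with $A=\emptyset$, gives $Z_{A_0}=Z$. Therefore

$$
\frac{Z_{A_{|\eta|}}}{Z}=\prod_{i=1}^{|\eta|}\frac{Z_{A_i}}{Z_{A_{i-1}}},
$$

and applying (8) to each factor yields (9). Keeping only the term $l=i-1$ in each denominator and using (4) yields (10).

On a tree, the spins along a path form a Markov chain in which the conditional mean of $\sigma_v$, given the preceding spin $\sigma_u$, is $\rho_N(J_{uv})\sigma_u$. Hence the correlation is the product in (10). ∎

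**Remark 1.** Each term of (10) is the correlation that the path would have in isolation, with independent rotations on its edges. Sharing spins with the rest of the graph can only reduce its contribution to (7). For $N=1$, (10) is the bound of [2].

## IV. Threshold Analysis

### A. Graphs of Bounded Degree

Let $\mathcal G$ be a finite or infinite graph of maximum degree at most $\Delta$, with $\Delta\ge3$. All edges have coupling $J$, and we abbreviate $\rho=\rho_N(J)$. Let $c_n$ be the largest number of paths of length $n$ that start at one vertex. The sequence $c_n$ is submultiplicative, so

$$
\mu=\lim_{n\to\infty}c_n^{1/n}\le\Delta-1
$$

exists. Define

$$
R(n)=\sum_{k\ge n}c_k\rho^k.\tag{11}
$$

If $\mu\rho<1$, then $R(n)$ is finite and decays exponentially in $n$. For a finite vertex set $\Lambda$, let $\langle\cdot\rangle_\Lambda$ refer to the model (1) on the subgraph induced by $\Lambda$.

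**Corollary 1.** For every finite $\Lambda$, every $x\in\Lambda$ and every $n\ge0$,

$$
\sum_{y\in\Lambda:\ \operatorname{dist}(x,y)\ge n}\langle\sigma_x\cdot\sigma_y\rangle_\Lambda\le R(n).\tag{12}
$$

Hence correlations decay exponentially, uniformly in $\Lambda$, whenever $\mu\rho_N(J)<1$.

*Proof:* Sum (10) over $y$. Every path that occurs starts at $x$ and has length at least $n$. ∎

The worst case over all graphs can now be computed exactly.

**Corollary 2.** The supremum of the susceptibility $\sum_y\langle\sigma_x\cdot\sigma_y\rangle$, over all finite graphs of maximum degree at most $\Delta$ and all vertices $x$, equals

$$
\frac{1+\rho}{1-(\Delta-1)\rho}\qquad\text{if }(\Delta-1)\rho<1,\tag{13}
$$

and it is infinite otherwise.

*Proof:* Since $c_k\le\Delta(\Delta-1)^{k-1}$ for $k\geq1$, (12) bounds the susceptibility by

$$
1+\sum_{k\ge1}\Delta(\Delta-1)^{k-1}\rho^k.
$$

By the equality case of Proposition 3, balls in the $\Delta$-regular tree attain the partial sums of this series. ∎

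### B. Aligned Boundary and External Field

Let $\mathcal G$ be infinite and connected, and fix a unit vector $\mathbf e$. Let $\langle\cdot\rangle^{+,h}_\Lambda$ denote the model in which all spins outside $\Lambda$ equal $\mathbf e$ and the term $h\sum_{v\in\Lambda}\sigma_v\cdot\mathbf e$, with $h\ge0$, is added to the exponent. Let $D$ be the distance from $x\in\Lambda$ to the complement of $\Lambda$.

**Proposition 4.** Suppose that $\mu\rho_N(J)<1$. Then

$$
0\le\langle\sigma_x\cdot\mathbf e\rangle^{+,h}_\Lambda\le R(D)+\rho_N(h)R(0).\tag{14}
$$

Further, for $h=0$ the density of $\sigma_x$ converges uniformly to $1$ as $D\to\infty$.

*Proof:* See Appendix B. ∎

Thus there is no spontaneous magnetization when $\mu\rho_N(J)<1$, and an aligned boundary leaves no trace in the law of a distant spin. The condition $(\Delta-1)\rho_N(J)<1$ is sharp for this conclusion too, apart from the case of equality. Indeed, for $N\geq2$ and $(\Delta-1)\rho_N(J)>1$, the law of the spin at the root of the $\Delta$-regular tree stays away from the uniform law under aligned boundary conditions [1].

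### C. The Hypercubic Lattice

We now take $\mathcal G=\mathbb Z^d$, so that $\mu=\mu_d$ is the connective constant. Let $\chi_L$ be the susceptibility on the torus of even side $L\ge4$. Two critical couplings are considered:

- $J_\chi$ is the infimum of the $J$ for which $\sup_L\chi_L=\infty$.
- $J_{\rm ord}$ is the infimum of the $J'$ such that $\liminf_L L^{-d}\chi_L>0$ for all $J>J'$.

Clearly $J_\chi\le J_{\rm ord}$. Monotonicity in $J$ is not assumed.

**Corollary 3.** For all $d\ge2$ and $N\ge1$, we have $J_\chi>J_0$, where $J_0$ solves $\rho_N(J_0)=1/\mu_d$.

*Proof:* A path on the torus lifts uniquely to a path in $\mathbb Z^d$ from a fixed starting point. Hence $\chi_L\le R(0)$, and $J_\chi\ge J_0$.

For strictness, consider the pattern that traverses three sides of a unit square. Kesten's pattern theorem [21, Theorem 7.2.3] gives $a>0$ and $\mu'<\mu_d$ such that, for all large $n$, at most $(\mu')^n$ paths of length $n$ contain this pattern fewer than $an$ times.

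At the last vertex of each occurrence, the denominator in (9) has at least two nonzero terms in its sum. Relative to (10), this gains a factor of at most

$$
\lambda=\frac{N+J\rho_{N+2}(J)}{N+2J\rho_{N+2}(J)}<1.
$$

The paths of length $n$ therefore contribute at most $\rho^n\big((\mu')^n+\lambda^{an}c_n\big)$ to $\chi_L$, for large $n$. The exponential growth rate of this expression is $\rho\max\{\mu',\lambda^a\mu_d\}$. It is continuous in $J$ and smaller than $1$ at $J_0$, so it is smaller than $1$ in a neighborhood of $J_0$. ∎

**Corollary 4.** Let $s=1/(2d)$. There is an absolute constant $C$ such that, for all $d\ge3$ and $N\ge1$,

$$
s+s^2+\Big(2+\frac N{N+2}\Big)s^3-Cs^4\ \le\ \frac{J_\chi}N\ \le\ \frac{J_{\rm ord}}N\ \le\ s+s^2+3s^3+Cs^4.\tag{15}
$$

*Proof:* Put $K=J_0/N$ and $r=1/\mu_d$. By (4),

$$
K=r\big(1+K\rho_{N+2}(J_0)\big)\ge r.
$$

Applying (4) to $\rho_{N+2}$ and using $\rho_{N+4}(J_0)\le J_0/(N+4)$ gives

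$$
\rho_{N+2}(J_0)\ge\frac N{N+2}\cdot\frac{K}{1+K^2}.
$$

Since $K^2/(1+K^2)$ is increasing, it follows that

$$
K\ge r+\frac N{N+2}\cdot\frac{r^3}{1+r^2}.
$$

By [22], $\mu_d=2d-1-s+O(s^2)$, so $r=s+s^2+2s^3+O(s^4)$. Corollary 3 now gives the lower bound.

The infrared bound of [14] states that

$$
J_{\rm ord}\le Nsg_d,\tag{16}
$$

where $g_d$ is the expected number of visits of simple random walk on $\mathbb Z^d$ to its starting point. The upper bound follows from $g_d=1+s+3s^2+O(s^3)$ [23]. ∎

**Remark 2.** The mean-field bound gives only $J_\chi/N\ge s$. Corollary 4 shows that both critical couplings equal $N\big(s+s^2+O(s^3)\big)$, as predicted by the formal expansion of [24]. The lower bound in (15) also has the third coefficient predicted there. We do not prove a matching upper bound at that order.

## V. Numerical Examples

We first check the expansion (7) on a triangle with vertices $1,2,3$, equal couplings and $N=1$. With $\theta=\tanh J$, the exact correlation is

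$$
\frac{\theta+\theta^2}{1+\theta^3}=J+J^2-\tfrac13J^3-\tfrac53J^4+O(J^5).
$$

Listing the configurations with at most three links in (8) gives

$$
\frac{Z}{Z_{\{1,2\}}}=1+\tfrac13J^2+\tfrac23J^3+O(J^4),\qquad
\frac{Z_{\{1,2\}}}{Z_{\{1,2,3\}}}=1+\tfrac23J^2+O(J^3).
$$

The two paths in (7) then contribute $J-\frac13J^3-\frac23J^4$ and $J^2-J^4$, up to $O(J^5)$, in agreement with the exact value.

Table I lists bounds for the cubic lattice. The lower bounds from Corollary 3 can be verified by hand from

$$
\rho_N(J)\le\frac{J}{N+\dfrac{J^2}{N+2+J^2/(N+4)}},\tag{17}
$$

which follows from (4). The third column uses only $\mu_3\le5$. The fourth uses the rigorous bound $\mu_3\le4.7387$ of [25]. The last column is (16), with $g_3=1.5163\ldots$

**TABLE I.** Bounds on the critical couplings of the $O(N)$ model on $\mathbb Z^3$.

| $N$ | Mean-field lower bound | Tree lower bound | Path lower bound | Upper bound [14] |
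|---|---|---|---|---|
| 3 | 0.500 | 0.614 | 0.650 | 0.759 |
| 4 | 0.666 | 0.822 | 0.870 | 1.011 |
| 5 | 0.833 | 1.029 | 1.090 | 1.264 |

For the Heisenberg model, the Monte Carlo estimate of the critical coupling is $0.693$ [26]. The path bound is about $6\%$ below this value, and the mean-field bound is about $28\%$ below it.

## VI. Conclusions

The two-point function of the ferromagnetic $O(N)$ model was expanded exactly over self-avoiding paths. Each path was shown to contribute no more than it would in isolation. It follows that, for every $N$, the regular tree has the largest susceptibility among graphs of a given maximum degree, and that exponential decay holds on all such graphs below the tree threshold. On $\mathbb Z^d$ the bound determines the critical coupling to second order in $1/d$.

The argument relies on the nonnegativity of the loop weights. Boundary spins that point in arbitrary directions introduce signs, so uniqueness of the Gibbs measure on general graphs up to the tree threshold is not settled here.

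## Appendix A: Proofs for the Path Expansion

### A. The Loop Expansion

Odd moments of a uniform spin vanish, and its even moments are

$$
\int\sigma^{i_1}\cdots\sigma^{i_{2n}}\,\mathrm d\sigma=\frac1{[N]_n}\sum_{\pi}\ \prod_{\{a,b\}\in\pi}\delta_{i_ai_b},\tag{18}
$$

where $\pi$ ranges over the pairings of $\{1,\ldots,2n\}$. This is the polarized form of (2). It also follows from Wick's formula, by writing a standard Gaussian vector as $|g|\sigma$ and using $\mathbb E|g|^{2n}=[N]_n$.

Expand the exponential in (1), give each factor $\sigma_u\cdot\sigma_v$ its own summation index, and apply (18) at every vertex. The indices must agree along each loop, so each loop contributes a factor $N$. The expansion converges absolutely, and it gives $Z=Z_\emptyset$.

### B. A Counting Lemma

Consider $k$ arcs, each with two distinct ends, and let $j$ of them be *marked*. A pairing of the ends joins the arcs into cycles. Give a cycle weight $N+2$ if it contains a marked arc, and weight $N$ otherwise. The weight of a pairing is the product of its cycle weights.

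**Lemma 1.**

(a) The total weight of all pairings is $[N]_k\,(N+2j)/N$. For $j=k$ this equals $[N+2]_k$.

(b) Add one further unmarked arc, called *distinguished*. The total weight of the pairings in which its cycle contains no marked arc is $[N]_{k+1}$.

*Proof:* Add the arcs one at a time. The marked arcs come first, then the distinguished arc if there is one, and then the others.

A pairing of $i+1$ arcs arises in exactly one way from a pairing of the first $i$ arcs. Either the new arc is closed on itself, or it is inserted into one of the $i$ existing pairs, in one of two orientations. Because the marked arcs come first, an insertion never changes the weight of a cycle.

Thus, when $i$ arcs are present, a marked arc multiplies the total by $N+2+2i$, and an ordinary unmarked arc multiplies it by $N+2i$. The total in (a) is

$$
[N+2]_j\prod_{i=j}^{k-1}(N+2i)=[N]_k\frac{N+2j}{N}.
$$

In (b), the distinguished arc must be closed on itself when it is added, since every existing cycle is marked. This gives the factor $N$. The later arcs are unrestricted, so the total is

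$$
[N+2]_j\cdot N\cdot\prod_{i=j+1}^{k}(N+2i)=[N]_{k+1}.\qquad∎
$$

### C. Proof of Proposition 2

Put $B=A\cup\{v\}$. A *partial configuration at $v$* consists of all link numbers and of the pairings at all vertices other than $v$. It determines the arcs at $v$. Mark those that visit $A$, and write $j=j_{v,A}$.

The *residual weight* is the product (6) without the vertex factor at $v$ and without the factors of the loops through $v$. It depends only on the partial configuration, and it is the same for $A$ and for $B$.

We sum the omitted factors over the pairings at $v$, using Lemma 1(a). For $w_A$ the sum is $(N+2j)/N$. For $w_B$ every loop through $v$ has weight $N+2$ and the vertex factor is $1/[N+2]_{n_v}$, so the sum is $1$. Therefore

$$
NZ_A=\sum_\omega w_B(\omega)\big(N+2j_{v,A}(\omega)\big).\tag{19}
$$

All terms are nonnegative, so $Z_B\le Z_A$. By induction, every $Z_A$ is at most $Z$. The empty configuration shows that $Z_A\geq1$. Dividing (19) by $Z_B$ proves the identity in (8).

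Each link between $v$ and a vertex $u\in A$ supplies one end of a marked arc. Since the marked arcs have $2j$ ends in total,

$$
2j_{v,A}\ge\sum_{u\in A}m_{uv}.
$$

It remains to show that, for $u\in A$,

$$
\mathbb E_B[m_{uv}]\ge J_{uv}\,\rho_{N+2}(J_{uv}).\tag{20}
$$

Write $J=J_{uv}$. Fix the link numbers on all edges except $\{u,v\}$, and the pairings at all vertices except $u$ and $v$. The fixed links form loops that avoid $u$ and $v$, together with strands whose two ends lie in $\{u,v\}$. Let $a$ be the number of strands that join $u$ to $v$.

Both $u$ and $v$ belong to $B$. Hence their vertex factors, and the factors of all loops through them, are those of dimension $N+2$. Let $m_{uv}=m$, and apply (18) in dimension $N+2$ to two independent uniform spins $\sigma,\sigma'$. A strand from a vertex to itself contributes $|\sigma|^2=1$ or $|\sigma'|^2=1$. Each of the other strands, and each of the $m$ direct links, contributes $t=\sigma\cdot\sigma'$. The sum of these vertex and loop factors over the pairings at $u$ and $v$ is therefore $\mathbb E[t^{a+m}]$.

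Summing against $J^m/m!$ shows that the fixed data contribute

$$
c\,\mathbb E[t^ae^{Jt}]\ \text{ to }Z_B,\qquad\text{and}\qquad c\,J\,\mathbb E[t^{a+1}e^{Jt}]\ \text{ to }Z_B\,\mathbb E_B[m_{uv}],
$$

with the same constant $c\ge0$.

Let $Q$ be the law of $t$ tilted by $e^{Jt}$. Its mean is $\rho_{N+2}(J)$, so it suffices to prove that $\operatorname{Cov}_Q(t,t^a)\ge0$.

- If $a$ is odd, both functions are increasing in $t$, so the covariance is nonnegative.
- If $a$ is even, symmetry of the untilted law gives $\mathbb E_Q\big[t\,\big|\,|t|\big]=|t|\tanh(J|t|)$. This function and $t^a=|t|^a$ are both nondecreasing in $|t|$, so the covariance is again nonnegative.

Summing over the fixed data proves (20). ∎

### D. Proof of Proposition 1

Fix $y$. For a vertex $v$, extend the definition of a configuration by adding one extra end, called a *source*, at $v$ and one at $y$. If $v=y$, both sources are at $y$. The sources take part in the pairings and are counted in the numbers $2n_u$. Such a configuration consists of closed loops and one open strand that joins the sources. Its weight is (6), multiplied by $N$ for the open strand.

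For $v,y\notin A$, let $W_A(v)$ be the total weight of the extended configurations whose open strand does not visit $A$. Applying (18) with the additional factor $\sum_i\sigma_x^i\sigma_y^i$ gives

$$
W_\emptyset(x)=Z\langle\sigma_x\cdot\sigma_y\rangle.\tag{21}
$$

We prove the two relations

$$
W_A(y)=Z_{A\cup\{y\}},\qquad
W_A(v)=\frac1N\sum_{w\notin A\cup\{v\}}J_{vw}\,W_{A\cup\{v\}}(w)\quad(v\ne y).\tag{22}
$$

In what follows, the residual weight also omits the factor $N$ of the open strand.

*The case $v=y$.* Fix a partial configuration at $y$ with $k$ arcs, and mark the arcs that visit $A$. Regard the two sources as the ends of a distinguished arc. Its cycle represents the open strand, which has weight $N$ and must contain no marked arc.

By Lemma 1(b), the sum over the admissible pairings at $y$ is $[N]_{k+1}$. This cancels the vertex factor $1/[N]_{k+1}$. Hence $W_A(y)$ is the sum of the residual weights. By Appendix A-C, this sum is $Z_{A\cup\{y\}}$.

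*The case $v\ne y$.* Fix a partial configuration at $v$. It has $k$ arcs at $v$ and one *tail*, which joins an end at $v$ to the source at $y$ without visiting $v$ in between. The tail belongs to the open strand for every pairing at $v$, so it must avoid $A$.

Regard the free end of the tail and the source at $v$ as the ends of a distinguished arc. Lemma 1(b) again cancels the vertex factor. Hence $W_A(v)$ is the sum of the residual weights of the partial configurations whose tail avoids $A$.

Let the first link of the tail lie on the edge $\{v,w\}$. Then $w\notin A\cup\{v\}$. Delete this link and replace its end at $w$ by a source. The result is a partial configuration at $v$ whose open strand joins $w$ to $y$ and avoids $A\cup\{v\}$. The vertex factor at $w$ is unchanged.

If the edge originally carried $m$ links, each resulting partial configuration has exactly $m$ preimages, one for each label of the deleted link. Since

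$$
m\,\frac{J_{vw}^m}{m!}=J_{vw}\,\frac{J_{vw}^{m-1}}{(m-1)!},
$$

the deletion extracts the factor $J_{vw}$.

It remains to sum the residual weights of the resulting partial configurations. In $W_{A\cup\{v\}}(w)$, the sum over the pairings at $v$ gives $1$ by Lemma 1(a), and the open strand gives $N$. The required sum is thus $W_{A\cup\{v\}}(w)/N$. This proves (22).

Finally, start from (21) and iterate (22). Every step moves to a vertex that has not been used before, and the iteration stops on reaching $y$. The terms are therefore indexed by the paths $\eta:x\to y$, and their sum is $Z$ times the right-hand side of (7). ∎

## Appendix B: Proof of Proposition 4

Allow a nonnegative field $h_v$ at each $v\in\Lambda$, and let $k_v$ be the number of neighbors of $v$ outside $\Lambda$. Add a vertex $g$ to $\Lambda$, with couplings $J_{vg}=k_vJ+h_v$. Conditioning on $\sigma_g=\mathbf e$ gives the model with aligned boundary. By rotation invariance, its magnetization at $x$ equals $\langle\sigma_x\cdot\sigma_g\rangle$, which is nonnegative.

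By (10) and (5),

$$
\langle\sigma_x\cdot\sigma_g\rangle\le\sum_{v\in\Lambda}\ \sum_{\substack{\eta:x\to v\\ \eta\subseteq\Lambda}}\rho^{|\eta|}\big(k_v\rho+\rho_N(h_v)\big).\tag{23}
$$

The terms containing $k_v$ count paths in $\mathcal G$ that stop at their first vertex outside $\Lambda$. These paths have length at least $D$, so their total is at most $R(D)$. Taking $h_v=h$ for all $v$ gives (14).

For the second claim, put $\varepsilon=R(D)$ and $\tau=\sigma_x\cdot\mathbf e$, and let $M(b)=\langle e^{b\tau}\rangle_\Lambda^{+,0}$. Apply (23) with $h_x=b$ and all other fields zero. The only path from $x$ to itself has length zero, so

$$
\frac{M'(b)}{M(b)}\le\varepsilon+\rho_N(b).
$$

Integrating over $b\in[0,1]$ and using (3) gives

$$
M(1)\le e^\varepsilon F_N(1).\tag{24}
$$

Let $f$ be the density of $\sigma_x$ at zero field. Expand the exponential and integrate out the other spins by (18). Each resulting strand contributes $1$ or $\tau$, and each loop contributes $N$. Hence $f=\sum_{k\ge0}\beta_k\tau^k$ with $\beta_k\ge0$ and $\sum_k\beta_k<\infty$.

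Under the uniform law, $\operatorname{Cov}(\tau^k,\tau^l)\ge0$ for all $k,l\geq0$. The covariance vanishes if $k$ and $l$ have different parities. Otherwise both functions are nondecreasing in $\tau$, or both are nondecreasing in $|\tau|$. It follows that

$$
\delta_l=\langle\tau^l\rangle_\Lambda^{+,0}-\int\tau^l\,\mathrm d\sigma=\operatorname{Cov}(f,\tau^l)\ge0.
$$

By (24),

$$
\sum_{l\ge1}\frac{\delta_l}{l!}=M(1)-F_N(1)\le(e^\varepsilon-1)F_N(1).
$$

Thus every $\delta_l$ tends to zero as $D\to\infty$. Since $f$ depends only on the bounded variable $\tau$, the law of $\sigma_x$ converges weakly to the uniform law.

Finally, conditioning on the neighbors of $x$ shows that $f$ is a mixture of the densities $e^{z\cdot\sigma}/F_N(|z|)$ with $|z|\le J\Delta$. These mixtures are uniformly bounded and equicontinuous. By the Arzelà–Ascoli theorem, the convergence of $f$ to $1$ is uniform. ∎
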